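# The area of a minimal Lagrangian torus grows quadratically with its spectral genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a minimal Lagrangian torus in $\mathbb{CP}^2$ of spectral genus $2d$ has area greater than $2\pi\lfloor (d+2)^2/4\rfloor$. The spectral curve may be singular. This makes the finite type theorem effective. It also proves Haskins' conjecture that the area, Legendrian index and stability index of special Lagrangian $T^2$-cones grow quadratically with $d$. We deduce that the Harvey–Lawson cone is the only such cone of density at most $2$. The underlying inequality for the Tzitzéica equation is shown to be sharp for infinitely many $d$.

## 1. Introduction

Give $\mathbb{CP}^2$ holomorphic sectional curvature $4$. An immersed minimal Lagrangian (totally real) torus can be parametrised by $\mathbb C/\Lambda$ with induced metric $2e^\omega|dz|^2$, where
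$$\omega_{z\bar z}=e^{-2\omega}-e^{\omega}.\tag{1}$$
For any smooth real $\Lambda$-periodic solution of (1), put
$$A=\int_{\mathbb C/\Lambda}2e^\omega\,dx\,dy .$$

### Known results

Ma and Ma [MM], following [BPW], proved that all these tori are of finite type. When the spectral curve is smooth, they expressed the tori by Prym theta functions. McIntosh [Mc] defined the spectral curve using the algebra of all polynomial Killing fields. Its arithmetic genus, the *spectral genus*, is an even number $2d$, and $d$ is the dimension of the Prym variety. Every $d$ occurs [CM].

The finite type theorem gives no explicit bound on $d$. The best bounds I know of are linear, and are due to Haskins [H, Theorems C and D]. For the link of a special Lagrangian $T^2$-cone with $d\ge3$, he proved
$$\operatorname{Area}>\tfrac{\pi}{3}d,\qquad \operatorname{l-ind}\ge\max\{\lceil \tfrac d2\rceil,7\},\qquad \operatorname{s-ind}\ge\max\{\lceil \tfrac{3d}2-8\rceil,d-1\}.$$
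Here l-ind and s-ind are the Legendrian and stability indices, recalled in §4. He conjectured that all three quantities grow quadratically with $d$. Quadratic area bounds are known for minimal tori in $S^3$ and CMC tori in $\mathbb R^3$ [FLPP], whose spectral curves are hyperelliptic.

Recently, the Clifford torus was shown to be the only embedded minimal Lagrangian torus in $\mathbb{CP}^2$ [LMY], and the one of least area [WXZ]. As noted in [WXZ], it follows that the Harvey–Lawson cone has least density among the non-planar special Lagrangian cones *whose link triple-covers its Hopf image*. For arbitrary minimal tori in $S^5$, the preprint [W] gives area at least $2\pi^2$. This is less than the area $4\pi^2/\sqrt3\approx7.26\pi$ of the Harvey–Lawson link, the Legendrian Clifford torus.

### New results

**Theorem A.** *Let $\omega$ be a smooth real $\Lambda$-periodic solution of (1) of spectral genus $2d$.*

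1. *We have $A>2\pi\lfloor d^2/4\rfloor$.*
2. *If $\omega$ comes from a minimal Lagrangian immersion $\mathbb C/\Lambda\to\mathbb{CP}^2$, then*
$$A>2\pi\left\lfloor (d+2)^2/4\right\rfloor .$$

In particular, the theta functions of [MM] describing a torus of area $A$ have fewer than $\sqrt{2A/\pi+1}-2$ variables.

**Corollary B (Haskins' conjecture).** *For a special Lagrangian $T^2$-cone of spectral genus $2d$, put $N=\lfloor (d+2)^2/4\rfloor$. Then*
$$\operatorname{Area}(\text{link})>2\pi N,\qquad \operatorname{l-ind}>\tfrac34N-1,\qquad \operatorname{s-ind}>\tfrac34N-7 .$$

**Theorem C.** *An immersed minimal Legendrian torus in $S^5$ either covers a unitary image of the Legendrian Clifford torus, or has area greater than $8\pi$. Thus the Harvey–Lawson cone, of density $\pi/\sqrt3$, is up to congruence the only special Lagrangian $T^2$-cone of density at most $2$.*

**Theorem D.** *For every $d\equiv2\pmod 4$, the infimum of $A$ over doubly periodic solutions of (1) of spectral genus $2d$ is exactly $2\pi\lfloor d^2/4\rfloor$.*

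Theorem D concerns part 1 of Theorem A. I do not claim that its solutions close up to tori, or that part 2 is sharp.

### Method

The spectral curve has an antiholomorphic involution without fixed points. We use it to regard the ring of functions on the curve as a quaternionic point of a Segal–Wilson Grassmannian. The corresponding tau function has subharmonic logarithm, and its growth measures $A$. Because the curve is trigonal, this tau function has a zero of order at least about $d^2/2$.

The computation of the order adapts [SW, §8]. The use of quaternionic positivity is inspired by [FLPP], and by Schmidt's idea [S] that poles of Baker–Akhiezer functions contribute to the Willmore energy.

## 2. The spectral curve and the holonomy

Let $\epsilon=e^{2\pi i/3}$ and $D=\operatorname{diag}(1,\epsilon,\epsilon^2)$. Let $T$ be the matrix exchanging the last two coordinates of $\mathbb C^3$. Equation (1) is the flatness of $\alpha=U\,dz+V\,d\bar z$, where
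$$U=\begin{pmatrix}0&0&\zeta e^{\omega/2}\\ \zeta e^{\omega/2}&\frac{\omega_z}2&0\\0&\zeta e^{-\omega}&-\frac{\omega_z}2\end{pmatrix},\qquad
V=\begin{pmatrix}0&-\zeta^{-1}e^{\omega/2}&0\\0&-\frac{\omega_{\bar z}}2&-\zeta^{-1}e^{-\omega}\\-\zeta^{-1}e^{\omega/2}&0&\frac{\omega_{\bar z}}2\end{pmatrix}.$$
This is the Lax pair of [MM, §1] with $\zeta=i\nu$. Define $F$ by $F^{-1}dF=\alpha$ and $F(0)=I$. Up to congruence, the Legendrian lift of a minimal Lagrangian torus is the first column of $F(z,\zeta_0)$ for some $|\zeta_0|=1$.

Put $\lambda=\zeta^3$ and $B=\mathbb C[\lambda^{\pm1}]$. Let $\mathcal M\cong M_3(B)$ be the algebra of matrix Laurent polynomials in $\zeta$ with $\xi(\epsilon\zeta)=D\xi(\zeta)D^{-1}$. The *polynomial Killing fields* are the maps $\xi:\mathbb C\to\mathcal M$ of bounded degree with $d\xi=[\xi,\alpha]$. They form an algebra $\mathcal R$, which we embed in $\mathcal M$ by evaluating at $z=0$. Write $\mathcal R^{an}=\mathcal R\otimes_B\mathcal O(\mathbb C^*)$.

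For doubly periodic $\omega$ we have $\mathcal R\ne B$. This is the finite type theorem ([BPW], [MM, Theorem 4.1]), whose proof uses only the periodicity of $\omega$.

Define
$$\xi^*(\zeta)=T\,\overline{\xi(-1/\bar\zeta)}\,T,\qquad \xi^\sigma(\zeta)=T\,\xi(-\zeta)^t\,T .$$
Then $\alpha^*=\alpha$ and $\alpha^\sigma=-\alpha$. Hence $F^*=F$, and both involutions preserve $\mathcal R$. Note that $\lambda^*=-1/\lambda$ and $\lambda^\sigma=-\lambda$.

The next lemma is essentially standard. We include a proof to cover singular curves.

**Lemma 1.** *Let $\omega$ solve (1) on $\mathbb C$, and suppose $\mathcal R\neq B$.*

*(a) There is a matrix $G(z,\zeta)$, holomorphic and invertible near $\zeta=\infty$, such that for all $\xi\in\mathcal R$*
$$G\xi G^{-1}=\operatorname{diag}\big(\xi_\infty(\epsilon^j\zeta)\big)_{j=0,1,2},\qquad F(z)=G(0)^{-1}e^{\int_0^z\Theta}\,G(z).$$
*Here $\xi_\infty$ is a convergent Laurent series in $\zeta^{-1}$, independent of $z$. The form $\Theta=\zeta D\,dz+O(\zeta^{-1})$ is closed and diagonal. Moreover, $G(z,\infty)$ is a constant matrix times $\operatorname{diag}(1,e^{-\omega/2},e^{\omega/2})$.*

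*(b) $\mathcal R$ is a commutative domain, and equals the commutant in $\mathcal M$ of any of its nonscalar elements. It has a $B$-basis $1,\xi_1,\xi_2$ that is linearly independent at each $\zeta\in\mathbb C^*$.*

*(c) If $\omega$ is $\Lambda$-periodic and $\gamma\in\Lambda$, then $\mu_\gamma=F(\gamma)$ is a $*$-invariant unit of $\mathcal R^{an}$, and*
$$(\mu_\gamma)_\infty=\exp\big(\gamma\zeta+(a\gamma-m\bar\gamma)\zeta^{-1}+O(\zeta^{-2})\big).\tag{2}$$
*Here $a$ is a constant, $m=A/(2|\Lambda|)$, and $|\Lambda|$ is the covolume.*

*Proof.* (a) The equation
$$p^3+3pp_z+p_{zz}-(\omega_{zz}+\omega_z^2)p=\zeta^3$$
has a unique formal solution $p=\zeta+\sum_{j\ge1}p_j\zeta^{-j}$. The $p_j$ are differential polynomials in $\omega$. The row
$$v=\big(1,\ \zeta^{-1}e^{-\omega/2}p,\ \zeta^{-2}e^{\omega/2}(p_z+p^2-\omega_zp)\big)$$
satisfies $v_z+pv=vU$. Let $G$ have rows $v(\epsilon^j\zeta)D^j$, and put $\Theta=G\alpha G^{-1}-dG\,G^{-1}$. The $dz$-part of $\Theta$ is $\Pi=\operatorname{diag}(p(\epsilon^j\zeta))$.

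If $\eta$ is a formal Laurent series and $\eta_z-[\eta,\Pi]$ is diagonal, then $\eta$ is diagonal: consider its highest off-diagonal term. By flatness, this applies to the $d\bar z$-part of $\Theta$. It also applies to $G\xi G^{-1}$, which is therefore diagonal and constant. The first entry of $\Theta$ is the closed form
$$\theta=p\,dz+\big(-e^\omega\zeta^{-1}+O(\zeta^{-2})\big)d\bar z .$$

For nonscalar $\xi$, the three eigenvalues $\xi_\infty(\epsilon^j\zeta)$ are distinct. They are algebraic, so their series converge. The normalised eigenvector $v$ then converges too, locally uniformly in $z$.

(b) The map $\xi\mapsto\xi_\infty$ embeds $\mathcal R$ in a field. The fraction field of $\mathcal R$ is a proper extension of $\mathbb C(\lambda)$ acting on $\mathbb C(\lambda)^3$, so it has degree $3$.

If $\xi(0)$ vanishes at $\lambda_0$, then so does $\xi(z)=F^{-1}\xi(0)F$, and $\xi/(\lambda-\lambda_0)\in\mathcal R$. Hence $\mathcal R$ is a direct summand of $\mathcal M$ of rank $3$. Since the commutant of a nonscalar element also has rank $3$, (b) follows.

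(c) $G$ is periodic, so $G(0)$ diagonalises $\mu_\gamma$. Thus $\mu_\gamma$ lies in the span of $1,\xi_1,\xi_2$ for large $\zeta$, and hence for all $\zeta$. By (b), its coefficients are holomorphic on $\mathbb C^*$. Finally, $(\mu_\gamma)_\infty=\exp\int_0^\gamma\theta$, and a closed periodic form has the same periods as its mean. ∎

The *spectral curve* $X$ is $\operatorname{Spec}\mathcal R$, completed by smooth points [Mc]. By (a) and the involution $*$, exactly two points are added, and $\lambda$ has divisor $3P_0-3P_\infty$.

Write $\bar f(\zeta)=\overline{f(\bar\zeta)}$. For $f\in\mathcal R$, the series $f_\infty$ and $f_0:=\overline{(f^*)_\infty}$ are the expansions of $f$ in local parameters at $P_\infty$ and $P_0$.

## 3. A quaternionic tau function

Fix $R>0$. Let $H=L^2(\{|\zeta|=R\},\mathbb C^2)=H_+\oplus H_-$, where $H_+$ is spanned by the nonnegative powers of $\zeta$. Define
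$$J(f_1,f_2)=(\bar f_2,-\bar f_1),\qquad g_z=\operatorname{diag}(e^{z\zeta},e^{\bar z\zeta}).$$
Then $J$ is antilinear, $J^2=-1$, and $Jg_z=g_zJ$.

Call a closed subspace $W\subset H$ *quaternionic* if $JW=W$, the projection $W\to H_+$ is Fredholm of index $0$, and the projection $W\to H_-$ is compact. Then each $W_z=g_z^{-1}W$ is also quaternionic.

We recall the tau function [SW, §3]. Choose an isomorphism $w=(w_+,w_-):H_+\to W$ with $w_+-1$ of trace class. Put
$$K_z=\big((g_z^{-1})_{++}\big)^{-1}(g_z^{-1})_{+-}:H_-\to H_+,\qquad \tau_W(z)=\det(w_++K_zw_-).$$
This real-analytic function is defined up to a nonzero constant factor. It is nonzero exactly where $W_z\cap H_-=0$. Also $\tau_W(z_0+z)$ is a constant multiple of $\tau_{W_{z_0}}(z)$.

The *degree* of a nonzero element of $H$ is the largest power of $\zeta$ occurring in it, if there is one. Let $S$ be the set of degrees of elements of $W$.

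**Lemma 2.** *Let $W$ be quaternionic. Then $S=\{s_0<s_1<\cdots\}$, with $s_i=i$ for large $i$. Put $\ell(W)=\ell(S)=\sum_i(i-s_i)$. Then*
$$\tau_W(z)=c\,|z|^{2\ell(W)}+O(|z|^{2\ell(W)+1}),\qquad c\ne0.$$

*Proof.* For $s\in S$, the coefficients of $\zeta^s$ in the elements of $W$ of degree at most $s$ form a nonzero $J$-invariant subspace of $\mathbb C^2$. This subspace must be all of $\mathbb C^2$.

For large $n$ we have $W+\zeta^nH_-=H$, so the index condition gives $\dim(W\cap\zeta^nH_-)=2n$. Thus $S$ has exactly $n$ elements below $n$. This proves the first claim.

The projection of $W$ to the closed span of the $\zeta^s\mathbb C^2$, $s\in S$, is injective and has index $0$. It is therefore an isomorphism. Its inverse gives a choice of $w$ for which $w_+-1$ has finite rank and
$$w(\zeta^ie_j)=\zeta^{s_i}e_j+(\text{terms of lower degree, with exponents outside }S).$$

The operator $(1,K_z)$ is block diagonal with respect to the two components of $\mathbb C^2$. The Cauchy–Binet expansion of [SW, §8] therefore reads
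$$\tau_W(z)=\sum_{S_1,S_2}\pm\, w^{S_1,S_2}\,\tau_{S_1}(z)\,\tau_{S_2}(\bar z).$$
Here $S_1,S_2$ run over increasing integer sequences whose $i$-th term is $i$ for large $i$, and $w^{S_1,S_2}$ is the corresponding minor of $w$. The scalar tau function $\tau_{S_j}(z)$ is a nonzero multiple of $z^{\ell(S_j)}$ [SW, §8].

A minor can be nonzero only if its rows can be matched to the columns so that each row has degree at most that of its column. This forces $\ell(S_1)+\ell(S_2)\ge2\ell(S)$, with equality only for $S_1=S_2=S$. That minor is $\pm1$. ∎

Applying Lemma 2 to every $W_z$ shows that $\tau_W$ has isolated zeros. Away from them, $W_z$ is the graph of an operator $C_z:H_+\to H_-$. Write
$$C_ze_j=\zeta^{-1}\sum_i\beta_{ij}(z)e_i+O(\zeta^{-2}).$$

**Lemma 3.** *We have $\partial_z\log\tau_W=-\beta_{11}$ and $\partial_z\partial_{\bar z}\log\tau_W=|\beta_{21}|^2$.*

*Proof.* We have $\tau_W(z+h)/\tau_W(z)=\det(1+K_hC_z)$. Let $E_i$ send $\zeta^{-1}e_i$ to $e_i$ and kill the other monomials of $H_-$. Then $K_h=-hE_1-\bar hE_2+\cdots$, with no terms involving both $h$ and $\bar h$.

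The two derivatives are therefore $-\operatorname{tr}(E_1C_z)=-\beta_{11}$ and $-\operatorname{tr}(E_1C_zE_2C_z)=-\beta_{12}\beta_{21}$. Finally, $JC_z=C_zJ$ gives $\beta_{12}=-\bar\beta_{21}$. ∎

## 4. Proofs of Theorem A and Corollary B

**Proposition 4.** *Let $\omega$ be $\Lambda$-periodic. Let $\mathcal R'\subset\mathcal R$ be a $*$-invariant $B$-subalgebra of rank $3$, with $\mu_\gamma\in\mathcal R'^{an}$ for all $\gamma\in\Lambda$. If its completed curve $X'$ has arithmetic genus $2n$, then $A>2\pi\lfloor n^2/4\rfloor$.*

*Proof.* **The subspace.** Take $R$ large, and let $W$ be the closure of $\iota(\mathcal R')$, where
$$\iota(f)=\zeta^{1-n}\,(\zeta^{-3}f_\infty,\ f_0).$$
This is Krichever's construction. See [SW, §6], which allows singular curves; its Mayer–Vietoris argument is unchanged for two marked points.

The elements of $W$ are, up to the displayed powers of $\zeta$, boundary values of holomorphic functions on $X'$ minus two discs. The projection to $H_-$ is compact. The kernel and cokernel of the projection to $H_+$ are $H^0$ and $H^1$ of
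$$\mathcal O_{X'}\big((n+1)P_\infty+(n-2)P_0\big).$$
This line bundle has degree $2n-1$, so the index is $0$ by Riemann–Roch.

The expansion of $\lambda$ at $P_0$ is $-\zeta^{-3}$. Hence $\iota(\lambda f^*)=J\iota(f)$, and $W$ is quaternionic.

**A zero of high order.** The element $\iota(1)$ has degree $1-n$, so $s_0\le 1-n$. The function $\lambda-\lambda^{-1}$ acts on both components as $\zeta^3-\zeta^{-3}$, so $S+3\subset S$. Thus $s_{i+1}\le s_i+3$, and
$$\ell(W)\ \ge\ \sum_{i\ge0}\max(n-1-2i,\,0)=\lfloor n^2/4\rfloor.\tag{3}$$

**An area formula.** Multiplication by $\mu_\gamma^{\pm1}$ preserves $W$. By (2) and $\mu_\gamma^*=\mu_\gamma$, the unit $\mu_\gamma$ acts as $g_\gamma h_\gamma$. Here $h_\gamma=I+O(\zeta^{-1})$ is diagonal, holomorphic and invertible on $|\zeta|\ge R$. Thus $W_{z+\gamma}=h_\gamma W_z$, and
$$\beta_{11}(z+\gamma)=\beta_{11}(z)+a\gamma-m\bar\gamma .$$

By Lemma 3, the function $\phi=\partial_z\log\tau_W+az-m\bar z$ is $\Lambda$-periodic and satisfies $\phi_{\bar z}=|\beta_{21}|^2-m$. By Lemma 2, near a zero $z_0$ of $\tau_W$ we have $\phi=\ell(W_{z_0})/(z-z_0)+O(1)$. Stokes' theorem on the torus minus small discs gives
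$$A=2m|\Lambda|=2\pi\sum_{z\in\mathbb C/\Lambda}\ell(W_z)+2\int_{\mathbb C/\Lambda}|\beta_{21}|^2\,dx\,dy.\tag{4}$$

**Strictness.** Suppose $\beta_{21}\equiv0$. Put $\chi=(\chi_1,\chi_2)=e_1+C_ze_1$, so that $g_z\chi\in W$. Then
$$g_z^{-1}\partial_{\bar z}(g_z\chi)=(\partial_{\bar z}\chi_1,\ \zeta\chi_2+\partial_{\bar z}\chi_2)\in W_z\cap H_-=0 .$$
By induction, every coefficient of $\chi_2$ vanishes. So a nonzero element of $W$ vanishes on one boundary circle. This is impossible because $X'$ is irreducible.

The proposition now follows from (3) and (4). ∎

**Proof of Theorem A.** For part 1, take $\mathcal R'=\mathcal R$.

For part 2, the matrix $\mu_\gamma(\zeta_0)$ fixes every point of the surface in $\mathbb{CP}^2$. A connected Lagrangian surface lies in no complex line, so this matrix is scalar. Since $\mu_\gamma^*=\mu_\gamma$, the matrix $\mu_\gamma(-\zeta_0)$ is scalar too.

Put $\Delta=\lambda^2-\zeta_0^6$ and
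$$\mathcal R'=B+\Delta\mathcal R=B\oplus B\Delta\xi_1\oplus B\Delta\xi_2 .$$
This is a $*$-invariant subalgebra, and $\mu_\gamma\in\mathcal R'^{an}$ by Lemma 1(b). Since $\dim\mathcal R/\mathcal R'=4$, its curve has arithmetic genus $2d+4$. Apply Proposition 4 with $n=d+2$. ∎

**Proof of Corollary B.** The Hopf map restricts to an isometric minimal Lagrangian immersion of the link. Theorem A gives the area bound.

By definition, l-ind is the number of Laplace eigenvalues of the link in $(0,6)$. On any Riemannian torus of area $A$, the $j$-th positive eigenvalue is at most $16\pi j/A$ [KNPP, §1.2]. Taking $j=\operatorname{l-ind}+1$ gives $\operatorname{l-ind}\ge 3A/(8\pi)-1$.

The stability index counts the eigenvalues in $[0,6]$ beyond those forced by constants, translations and $SU(3)$ [H]. Exactly six of the forced eigenvalues lie in $(0,6)$. Hence $\operatorname{s-ind}\ge\operatorname{l-ind}-6$. ∎

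## 5. Proof of Theorem C

For $d\ge2$, Theorem A gives $A>8\pi$. So assume $d\le1$.

**Step 1: $\omega$ is constant in some direction.** We first find a nonconstant $\xi\in H^0(P_0+P_\infty)$. For $d=0$ this is Riemann–Roch.

For $d=1$ we have $h^0(2P_0+2P_\infty)\ge3$, and $\sigma$ negates both local parameters. A nonzero $\sigma$-odd element of this space has at most simple poles, as required. If all its elements were even, one of them would have a double pole at $P_\infty$ and no other pole. Together with $\lambda$, this would leave at most one Weierstrass gap at $P_\infty$, contradicting genus $2$.

We may take $\xi^*=\xi$. By Lemma 1(a), $\xi=\alpha(Z)+\eta$, where $Z\neq0$ is a constant real vector field and $\eta$ is diagonal and independent of $\zeta$. The Killing equation becomes $Z\alpha+d\eta=[\eta,\alpha]$. Its $(2,1)$ and $(1,2)$ entries give
$$\tfrac12Z\omega=\eta_2-\eta_1=\eta_1-\eta_2 .$$
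Hence $Z\omega=0$.

**Step 2: the area of one period.** If $\omega$ is constant, the surface covers a Clifford torus. Otherwise write $z=c(s+it)$, where $\omega=\omega(t)$ and $2\pi c$ is primitive in $\Lambda$. The metric is $\rho(t)(ds^2+dt^2)$, with $\rho=2|c|^2e^\omega$. The torus consists of $n\geq 1$ cylinders, each spanning one minimal period of $\rho$.

The frame $F(\cdot,\zeta_0)$ is $\Lambda$-periodic, and $\alpha$ is independent of $s$. So in suitable unitary coordinates the immersion is $(e^{iw_js}y_j(t))_{j=1,2,3}$, with integers $w_j$ of sum $0$. The $iw_j$ are the eigenvalues of $\alpha(\partial_s)$. The immersion is Legendrian in $S^5$, so
$$\sum|y_j|^2=1,\qquad\sum w_j|y_j|^2=0,\qquad\sum w_j^2|y_j|^2=\rho.\tag{5}$$

Put $E=\frac12\sum w_j^2=w_1^2+w_1w_2+w_2^2$. Computing the norm of $\alpha(\partial_s)$ gives
$$\dot\rho^2=4\,(E\rho^2-\rho^3-4|c|^6).\tag{6}$$
Write $4|c|^6=\frac4{27}E^3(1-\kappa^2)$ with $0<\kappa<1$. Substitute
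$$\rho=\tfrac E3\Big(1+2\cos\tfrac{\pi+2u}3\Big),\qquad \sin u=\kappa\sin\vartheta,\qquad |u|\le|\vartheta|\le\tfrac\pi2 .$$
Then $E\rho^2-\rho^3=\frac4{27}E^3\cos^2u$ and $\rho\,|d\rho|=\frac8{27}E^2\cos u\,\cos(\frac\pi6+\frac u3)\,du$. Over one period we get
$$\int\rho\,dt=\frac{2\sqrt E}3\int_{-\pi/2}^{\pi/2}\cos\frac u3\,d\vartheta>\frac{2\sqrt E}3\int_{-\pi/2}^{\pi/2}\cos\frac\vartheta3\,d\vartheta=2\sqrt E .$$
Hence $A>4\pi n\sqrt E$. Since $E\neq2$, it remains to exclude the cases $E=3$ and $E=n=1$.

**Step 3: the two remaining cases.** If $E=3$, the weights are $\pm(1,1,-2)$ up to order. Then (5) gives $\rho\equiv2$, a contradiction.

If $E=n=1$, order the weights as $(1,0,-1)$. Then $y_2$ has the period of $\rho$, and by minimality it solves $\ddot y=-2\rho y$. It never vanishes, because $|y_2|^2=1-\rho>0$ by (5) and (6).

Every nonzero real periodic solution satisfies $\int\rho y\,dt=0$, so it has at least two zeros per period. Thus $\operatorname{Re}y_2$ and $\operatorname{Im}y_2$ are independent, and all solutions are periodic.

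By (6), $f=\rho-\frac23$ solves $\ddot f=-6\rho f$ and has exactly two zeros per period. Choose a nonzero real solution $y$ vanishing at a zero of $f$. By Sturm comparison, $f$ vanishes strictly between consecutive zeros of $y$. So $f$ has at least three zeros per period, a contradiction. ∎

## 6. Proof of Theorem D

Let $d=2k$ with $k$ odd, and let $\Lambda=\mathbb Z[\epsilon]$. We glue the spectral curve of an operator of Halphen type to its complex conjugate.

### Step 1. The limiting curve

Let $(n_0,n_1,n_2)=(1-2k,\,k+2,\,k)$, let $\wp$ be the Weierstrass function of $\Lambda$, and put
$$L=\partial^3-3k^2\wp\,\partial+\tfrac12n_0n_1n_2\,\wp'.$$
The indices of $L$ at $0$ are the $n_j$. They are odd and distinct modulo $3$. By [ER, §§2.4–2.5], $L$ commutes with an operator of order prime to $3$, and $V_\lambda=\ker(L-\lambda)$ consists of meromorphic functions.

Let $\mathcal C$ be the algebra of differential operators commuting with $L$, viewed over $\mathbb C[\lambda]$ with $\lambda=L$. By Schur's theorem it is commutative, and its elements are linear combinations of the $(L^{j/3})_+$. They are therefore Fuchsian, with elliptic coefficients. An element that kills $V_{\lambda_0}$ is divisible by $L-\lambda_0$.

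The proof of Lemma 1 now applies, with $p=\zeta+k^2\wp\,\zeta^{-1}+\cdots$. It shows that translation by $\gamma\in\Lambda$ acts on the $V_\lambda$ as a unit $\mu_\gamma\in\mathcal C\otimes_{\mathbb C[\lambda]}\mathcal O(\mathbb C)$. For this lattice $\int_\gamma\wp\,dz=-\pi\bar\gamma/|\Lambda|$, so
$$(\mu_\gamma)_\infty=\exp(\gamma\zeta-m_0\bar\gamma\zeta^{-1}+\cdots),\qquad m_0=\pi k^2/|\Lambda|.\tag{7}$$

The rotations of $\Lambda$ induce automorphisms $r$ and $\sigma$ of $\mathcal C$, acting by $\zeta\mapsto\epsilon\zeta$ and $\zeta\mapsto-\zeta$. Let $y_0=1$, and for $j=1,2$ let $y_j$ generate the $\epsilon^j$-eigenspace of $r$. For some polynomials $P,Q$ in $\lambda$,
$$y_1^2=Qy_2,\qquad y_2^2=Py_1,\qquad y_1y_2=PQ.\tag{8}$$

*Claim: $P$ and $Q$ are even, have degrees $k-1$ and $k+1$, and do not vanish at $0$.*

No nonzero Floquet solution in $V_\lambda$ vanishes at $z=0$. Otherwise its logarithmic derivative would be an elliptic function with poles and only positive residues.

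The space $V_\lambda$ has a basis $\phi_j\in z^{n_j}(1+z^3\mathbb C[\lambda][[z^3]])$. By symmetry, $y_j\phi_j=c_j(\lambda)\phi_0$ with $c_j$ a polynomial. Suppose $c_j(\lambda_0)=0$. Then no element of $\mathcal C\phi_j\subset V_{\lambda_0}$ has a $\phi_0$-component. This subspace is translation invariant, so it contains a Floquet solution vanishing at $0$, which is impossible. Hence $c_j$ is a nonzero constant.

Let $N_j$ be the order of $y_j$. Put $z=\delta x$ and $\lambda=\delta^{-3}$, and let $\delta\to0$. Then $\delta^3L$, $\delta^{N_j}y_j$ and $\delta^{-n_j}\phi_j$ have limits $L^0$, $y_j^0$ and $\phi^0_j$. The cube of $y_j^0$ is a nonzero multiple of $(L^0)^{N_j}$, so $y_j^0\phi_j^0\ne0$. Thus $\delta^{N_j-n_j+n_0}c_j$ has a finite nonzero limit. This gives $N_1=3k+1$ and $N_2=3k-1$, and the degrees follow from (8).

At $\lambda=0$ all the $\phi_j$ are odd, so $\mu_\gamma=\mu_{-\gamma}$ on $V_0$. Thus $\Lambda$ acts on $V_0$ through $\Lambda/2\Lambda$. The action is nontrivial, since $\phi_1$ is not a Floquet solution. By the symmetry $r$, each of the three nontrivial characters occurs once.

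So $\mathcal C/\lambda\mathcal C\cong\mathbb C^3$, and $\sigma$ acts trivially on it. Hence $P(0)Q(0)\ne0$. Since $y_j^\sigma=\pm y_j$, it also follows that $y_j^\sigma=y_j$, so $P$ and $Q$ are even. This proves the claim.

Rescale the $y_j$ so that $P(0)=Q(0)=1$. Write $\mu_1=\sum_{j=0}^2 b_j(\lambda)y_j$, with $b_j$ entire. Its three values over $\lambda=0$ are real, so $b_0(0)\in\mathbb R$ and $b_2(0)=\overline{b_1(0)}$.

### Step 2. Gluing

Let $c=(P,Q)$ vary among pairs of even polynomials of these degrees with constant term $1$. This gives $k$ complex parameters. Denote the pair from Step 1 by $c_0$.

For $t\ge0$, impose $\lambda\lambda'=-t^2$ and put
$$\mathbf P=P(\lambda)\bar Q(\lambda'),\qquad \mathbf Q=Q(\lambda)\bar P(\lambda').$$
Let $\mathcal R_{c,t}$ be the algebra defined by (8) with $\mathbf P,\mathbf Q$ in place of $P,Q$. It carries $r$, $\sigma$, and the antilinear involution $*$ exchanging $\lambda\leftrightarrow\lambda'$ and $y_1\leftrightarrow y_2$. For $t>0$, $\mathbf{PQ}$ has $4k$ zeros in $\mathbb C^*$, counted with multiplicity. By Riemann–Hurwitz, the completed curve has arithmetic genus $4k=2d$.

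Fix $R$ large and take $(c,t)$ close to $(c_0,0)$. Work over $|\lambda|,|\lambda'|\le 2R^3$. Put
$$b=\sum b_j(\lambda)y_j,\qquad u=b+b^*-\sum b_j(0)y_j .$$
Then $u^*=u$, and $u=b$ where $\lambda'=0$. So $uu^\sigma=1$ at $(c_0,0)$. For nearby parameters, $\hat u=u\,(uu^\sigma)^{-1/2}$ is a $*$-invariant unit with $\hat u\hat u^\sigma=1$.

On $|\zeta|=R$, define $\varphi=\log(e^{-\zeta}\hat u_\infty)$ by continuity from $(c_0,0)$, where it has only negative powers of $\zeta$. The function $\varphi$ is odd.

Let $h=\sum h_j(\lambda)y_j$, where the $h_j$ are odd power series converging absolutely on $|\lambda|\le R^3$. Let $v$ lie in the span of the $k$ monomials $\zeta^n$ with $0<n\le3k-2$ and $\gcd(n,6)=1$. Consider the equation
$$\big[(h+h^*)_\infty\big]_++v=[\varphi]_+,\tag{9}$$
where $[\,\cdot\,]_+$ keeps the positive powers of $\zeta$.

At $t=0$ we have $(h^*)_\infty=0$. The left side of (9) is then an isomorphism onto the odd power series converging absolutely on $|\zeta|\le R$. To see this, split the exponents modulo $6$, and note that $\zeta^{-N_j}(y_j)_\infty$ is an invertible series in $\zeta^{-6}$.

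The left side is a real-linear operator depending continuously in norm on $(c,t)$. So (9) has a unique solution for nearby parameters. Write $v=\Phi(c,t)\in\mathbb C^k$. The map $\Phi$ is continuous, $\Phi(\cdot,0)$ is holomorphic, and $\Phi(c_0,0)=0$.

Suppose $\Phi(c,t)=0$. Then $\mu=\hat u\,e^{-h-h^*}$ extends to an analytic unit on the whole affine curve, with
$$\mu^*=\mu,\qquad\mu\mu^\sigma=1,\qquad\mu_\infty=\exp\big(\zeta-m(c,t)\zeta^{-1}+\cdots\big).\tag{10}$$
Here $m(c,t)$ is continuous and $m(c_0,0)=m_0$.

### Step 3. The zero $c_0$ of $\Phi(\cdot,0)$ is isolated

Suppose not. Then there is a nonconstant holomorphic arc $c(s)$ of zeros through $c_0$. It gives curves $Y_s$ defined by (8), with units $\mu$ depending holomorphically on $s$.

By Liouville's theorem, $\mu\cdot r\mu\cdot r^2\mu=1$. Put $p=\log\mu$ and $q=\log r\mu$. Then the form $dp\wedge dq$ on the total space is $r$-invariant, so it equals $\Omega(\lambda,s)\,d\lambda\wedge ds$.

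The function $\Omega$ is holomorphic off the branch locus. It is locally square integrable, because $dp\wedge dq$ is the restriction of a holomorphic form to an analytic surface. So $\Omega$ is holomorphic everywhere. By (10), $\Omega=O(1/\lambda)$, and hence $\Omega=0$. Therefore, near $\infty$, $q$ is a function of $p$ that does not depend on $s$.

On the compact normalisation of $Y_s$, the function $f=dq/dp$ is meromorphic. It is nonconstant because $m\neq0$. The function $f$ and its $p$-derivatives generate the function field of a quotient curve, to which $dp=df/(df/dp)$ descends. Since $dp$ has a single pole, of order two, the quotient map has degree one.

So the function field of $Y_s$, as a subfield of $\mathbb C((1/p))$, is independent of $s$. Hence the normalisation, $\mu$, $r$ and $\sigma$ are independent of $s$. So is $\lambda$, being the unique $r$-invariant, $\sigma$-odd function with leading term $p^3$ and no other pole.

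Over the roots of $PQ$ we have $\mu=r\mu$. These roots therefore lie in a fixed discrete set, and $c(s)$ is constant. This is a contradiction.

An isolated zero of a holomorphic map $\mathbb C^k\to\mathbb C^k$ has positive local degree. Hence for all small $t>0$ there are $c_t$ with $\Phi(c_t,t)=0$, and $c_t\to c_0$ as $t\to0$.

### Step 4. The solutions

Take $c=c_t$. Factor $PQ=g(\lambda)g(-\lambda)$ into coprime factors with $g(0)=1$, and put $\Gamma=g(\lambda)\bar g(\lambda')$. Then $\Gamma^*=\Gamma$ and $\Gamma\Gamma^\sigma=\mathbf{PQ}$. For small $t$, $\Gamma$ and $\Gamma^\sigma$ have no common zero.

Substitute $\zeta\mapsto t^{1/3}\zeta$, so that $\lambda^*=-1/\lambda$ as in §2. Define elements of $\mathcal M$ by
$$M_1=\zeta\begin{pmatrix}0&0&-\Gamma^\sigma\\ \Gamma&0&0\\0&-\mathbf Q/\lambda&0\end{pmatrix},\qquad
M_2=M_1^*=\zeta^{-1}\begin{pmatrix}0&\Gamma^\sigma&0\\0&0&-\lambda\mathbf P\\-\Gamma&0&0\end{pmatrix}.$$
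They satisfy the relations of $\mathcal R_{c,t}$, and $M_j^\sigma=M_j$. Also $1,M_1,M_2$ are linearly independent at every $\zeta\in\mathbb C^*$.

For $\kappa\in\mathbb C^*$, put $\xi=\kappa\lambda M_1+(\kappa\lambda M_1)^*$. Then $\xi^*=\xi$ and $\xi^\sigma=-\xi$. Its degree is $3k+4\equiv1\pmod 6$, and its top coefficient has a nonzero scalar cube, which we normalise by the choice of $\kappa$.

By [MM, §§2 and 4], such an element is the initial value of a polynomial Killing field of a smooth real solution $\omega$ of (1) on $\mathbb C$. This holds up to conjugation by a constant matrix $\operatorname{diag}(1,e^{i\vartheta},e^{-i\vartheta})$, which respects $*$ and $\sigma$. By Lemma 1(b), the Killing algebra of $\omega$ is $\mathcal R_{c,t}$. So $\omega$ has spectral genus $2d$.

Let $\gamma=t^{1/3}$ or $\gamma=\epsilon t^{1/3}$. By (10), one of the $r^j\mu$ is a $*$-invariant unit $M\in\mathcal R^{an}$ with
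$$M_\infty=\exp\big(\gamma\zeta-t^{-2/3}m(c_t,t)\,\bar\gamma\,\zeta^{-1}+\cdots\big).$$
Consider $C=F(z+\gamma)^{-1}MF(z)$. By Lemma 1(a) it is holomorphic at $\zeta=\infty$. Its value there is $\operatorname{diag}(1,e^{\delta/2},e^{-\delta/2})$, where $\delta=\omega(z+\gamma)-\omega(z)$.

Since $C^*=C$, it is also holomorphic at $\zeta=0$, and hence constant in $\zeta$. The identity $C^*=C$ then forces $\delta=0$. Thus $\omega$ is periodic for $t^{1/3}\Lambda$, and $M=F(\gamma)$.

Comparing with (2) for both values of $\gamma$, and using (7), we get
$$A=2\,m(c_t,t)\,|\Lambda|\ \longrightarrow\ 2\pi k^2=2\pi\lfloor d^2/4\rfloor\qquad(t\to0).$$
Together with Theorem A, this proves Theorem D. ∎
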